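# Tight Memory-Sample Tradeoffs for Sparse PCA and Planted Submatrices in Long Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, the memory needed to detect a sparse principal component in a long stream. Consider the spiked covariance model with dimension $d$, sparsity $k$, signal strength $\alpha$ and $n$ samples, where $d^3\le n\le d^{10}$. If the number of passes times the memory is $M\le d^2$, the detection threshold is
$$n\alpha^2=\tilde\Theta\Big(\min\Big\{d,\ \frac{dk}{\sqrt M},\ k^2+\frac{dk}{M}\Big\}\Big).$$
Storing part of the sample covariance matrix and searching it exhaustively is therefore optimal throughout the conjectured hard phase. The memory requirement also jumps by a polynomial factor at the conjectured threshold for polynomial-time algorithms. We prove a similarly tight bound throughout the hard phase of planted submatrix detection, when the matrix arrives by additive updates.

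Both results are unconditional and follow from one lower bound for interactive protocols. Its proof shows that the posterior of the planted support stays *spread*, in the sense of the sunflower lemma, even when the transcript carries much information about that support.

## 1 Introduction

Detection problems with a sparse planted structure usually have three phases. With little data, detection is impossible. With plenty of data, a simple statistic succeeds. In between lies a *hard phase*, where the known algorithms use exhaustive search. The hardness of this phase is conjectural for running time. For the memory of a streaming algorithm, one can hope to measure it exactly.

Garg, Hastings, Pabbaraju and Sharan [GHPS26] recently gave a general framework for multi-pass memory lower bounds on such problems. Their bounds are nearly tight for logarithmic memory in several settings, but they leave polynomial gaps in the hard phase. The natural algorithm there keeps all the information about a few coordinates and then searches it. Is this optimal? And does memory undergo a transition where running time is believed to? We answer both questions for long streams. Our main example is the following.

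**Problem 1.1 (Sparse PCA detection).** Let $1\le k\le d$ and $0<\alpha\le1$. Given $n$ samples in $\mathbb R^d$, distinguish between two cases.

1. *Null:* the samples are i.i.d. from $N(0,I)$.
2. *Planted:* $v$ is uniform among the vectors in $\{-1,0,1\}^d$ with $k$ nonzero entries, and the samples are i.i.d. from $N(0,I+\frac\alpha k vv^\top)$.

Write $\lambda=n\alpha^2$. Up to logarithms, detection is possible when $\lambda\gg k$ [BR13a]. Polynomial time is believed to require $\lambda\gg\min\{k^2,d\}$ [BR13b, BB19]. We show that for $p$ passes and $s$ bits of memory, the threshold in long streams is
$$\lambda^*(M)=\min\Big\{d,\ \frac{dk}{\sqrt M},\ k^2+\frac{dk}{M}\Big\},\qquad M=ps. \tag{1}$$

### 1.1 Our general framework

Suppose each of $N$ players holds a weak observation of the same matrix $vv^\top$, where $v$ is $k$-sparse. Let $\mu$ be the signal-to-noise ratio of a planted entry after all observations are pooled. The prior on $v$ need only be *spread*: each set $U$ lies in the support of $v$ with probability at most $(k/d)^{|U|}$.

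**Theorem 1.2 (Informal version of Theorem 4.2).** *Suppose $\mu$ is below the thresholds of the entrywise test, the spectral test and the sum test. Then every interactive protocol that detects $v$ communicates $\tilde\Omega(\min\{d^2,\ d^2/(k^2\mu^4)\})$ bits per player on average.*

The distributed data processing inequalities of [BGM+16, GHPS26] compare the null transcript with the transcript for a *fixed* planted vector. Their conclusions therefore hold even against a referee who is told $v$ at the end. In the hard phase of sparse PCA, such a referee succeeds from $O(dk/\lambda)$ diagonal entries of the sample covariance. The correct memory bound is the square of this number, so it needs a different argument.

### 1.2 Application to sparse PCA

**Theorem 1.3 (Informal version of Theorem 5.1).** *For $d^3\le n\le d^{10}$, the least value of $ps$ that suffices for Problem 1.1 is given by the following table, up to polylogarithmic factors. One pass attains it.*

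| Phase | Range of $\lambda$ | $ps$ | What an optimal algorithm stores |
|---|---|---|---|
| Hard | $k\ll\lambda\ll\min\{k^2,d\}$ | $(dk/\lambda)^2$ | a principal submatrix of the sample covariance |
| Easy | $k^2\ll\lambda\ll d$ | $dk/\lambda$ | sums of diagonal entries |
| Easy | $\lambda\gg d$ | $1$ | the trace |

Reaching the statistical limit thus takes $\tilde\Omega(d^2/p)$ bits, however sparse the spike is. When $\lambda$ crosses $\min\{k^2,d\}$, the requirement falls from $(d/k)^2$ to $d/k$ if $k\ll\sqrt d$. It falls from $k^2$ to polylogarithmic if $k\gg\sqrt d$.

For comparison, [GHPS26] prove $ps=\tilde\Omega(d^{1-\epsilon}/(kn))$ for small constant $\alpha$, a bound that is always sublinear in $d$. Dagan and Shamir [DS18], building on [Sha14], obtain tight tradeoffs for identifying a single weakly correlated pair of coordinates.

The assumption $n\ge d^3$ is a real restriction. It means that our lower bound concerns polynomially small $\alpha$, as does [DS18]. We do not settle the case of constant $\alpha$. Some restriction is necessary for (1): when $n\ll dk/\lambda$, storing the selected coordinates of every sample is cheaper than storing their covariance.

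### 1.3 Application to planted submatrices

The Gaussian counterpart of planted biclique asks whether a $d\times d$ matrix of standard normals contains a $k\times k$ submatrix with mean $\mu$. Its hard phase is $1/k\ll\mu^2\ll\min\{1,d^2/k^4\}$ [BI13, MW15].

**Theorem 1.4 (Informal version of Theorem 6.2 and Corollary 6.3).** *Throughout the hard phase, detection in a matrix that arrives by additive updates has complexity $ps=\tilde\Theta(d^2/(k^2\mu^4))$. This holds even when the updates are i.i.d. given the planted set. The same number of adaptive linear measurements is necessary.*

For $k\le\sqrt d$ and $\mu=1/\mathrm{polylog}(d)$, the bound is $\tilde\Theta(d^2/k^2)$. The $\tilde\Omega(d^2/k^4)$ biclique bound of [GHPS26] is for a different model, in which each row arrives whole.

### 1.4 Other Related Work

Dudeja and Hsu [DH24] derive memory bounds from communication bounds for tensor PCA and related estimation problems. Pensia et al. [PGV+26] prove one-pass bounds for non-Gaussian component analysis, including a sparse version. Their general theorem needs at least three matching moments, which excludes the spiked covariance model. Rashtchian et al. [RWYZ21] study communication and sketching for planted problems. Huleihel, Mazumdar and Pal [HMP21] obtain the rate of Theorem 1.4 for non-adaptive queries to single entries.

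Our proof borrows several ideas. Discarding the hypotheses on which an algorithm has been lucky is Raz's truncation method [Raz17]. Our last step bounds a low-overlap second moment, as in the Franz–Parisi criterion [BEH+22]. We use the spread lemma [ALWZ21, FKNP21] to control a supremum over a random set, in the spirit of Talagrand's selector process conjecture, proved in [PP24]. The estimates for that supremum follow the method of [RV07].

## 2 Technical Overview

A principal submatrix with $M$ entries contains about $j=k\sqrt M/d$ planted coordinates, which carry signal energy $\mu^2j^2$. A referee who knows $v$ needs this energy to exceed $1$. Without $v$, it must also pay for the search over $j$-subsets, so one needs $\mu^2j^2\gtrsim j$. We show that every protocol has to pay for this search.

**Superposing signals.** Let $R(v)$ be the likelihood ratio of a transcript. We want to bound products $R(v_1)\cdots R(v_q)$, and we compare them with the likelihood ratio for planting all $q$ signals at once. The latter has mean one under the null, however interactive the protocol is. Suppose the $v_a$ are drawn independently from a distribution $\sigma$. Then the average logarithmic loss in the comparison is about $q^2\mu^2\|T(\mathbb E_\sigma vv^\top)\|^2$. Here $T$ is a linear map determined by the transcript. It has small operator norm, and its squared Hilbert–Schmidt norm is $O(M)$.

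**Good supports.** To each $T$ we attach a family of good supports. If $\sigma$ lives on good supports, the loss is small compared with the expected overlap of two draws from $\sigma$, up to an additive term. Taking $q\approx\ln d$, we deduce that the posterior restricted to good supports is spread. In the other direction, the spread lemma shows that a spread measure gives exponentially small mass to supports that are not good.

**Closing the argument.** A single bit barely changes $T$. The two implications can therefore be alternated along the protocol, and the true support stays good to the end. A spread posterior rarely produces two draws with a large overlap. Large overlaps are what make the usual second moment diverge in the hard phase, and the remaining overlaps contribute $1+o(1)$.

**Organization of the paper.** Section 3 collects standard tools. Section 4 proves the general lower bound, and Sections 5 and 6 apply it. Supporting calculations appear in the appendices.

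## 3 Preliminaries

Throughout, $d$ is sufficiently large, $L=\ln d$ and $\gamma=k/d$. Constants are absolute, and $o(1)$ is uniform in all parameters as $d\to\infty$. We write $S(v)$ for the support of $v$ and $\langle A,B\rangle=\mathrm{tr}(A^\top B)$. The *advantage* of a test is the absolute difference between its acceptance probabilities in the two cases.

**Streams and protocols.** A streaming algorithm keeps $s$ bits between samples. Its updates are arbitrary and may use free public and private randomness. In a *blackboard protocol*, players write one bit at a time, and the bits written so far determine who writes next. If a stream is cut into $N$ consecutive blocks, a $p$-pass algorithm gives an $N$-player protocol with $Nps$ bits.

**Spread measures.** A random set $S\subseteq[d]$ is *$\rho$-spread* if $\Pr[U\subseteq S]\le\rho^{|U|}$ for every $U$. A *$\kappa$-random set* contains each element independently with probability $\kappa$.

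**Fact 3.1 (Spread lemma [ALWZ21, FKNP21]; see [MNSZ22, Theorem 1.2]).** *There is a constant $K$ with the following property. If $S$ is $\rho$-spread, then a $\min\{1,K\rho L\}$-random set contains a possible value of $S$ with probability at least $0.9$.*

**Fact 3.2 (Matrix Bernstein [Tro15, Theorem 6.1.1]).** *Let $Z$ be a sum of independent centered $d_1\times d_2$ matrices, each of operator norm at most $1$. Let $\tau=\max\{\|\mathbb EZZ^\top\|_{op},\|\mathbb EZ^\top Z\|_{op}\}$. Then $\mathbb E\|Z\|_{op}=O\big(\sqrt{\tau\ln(d_1+d_2)}+\ln(d_1+d_2)\big)$.*

We also use three standard inequalities.

- A centered $\ell$-Lipschitz function $f$ of a standard Gaussian vector satisfies $\mathbb Ee^f\le e^{\ell^2/2}$.
- A $d\times d$ standard Gaussian matrix satisfies $\Pr[\|X\|_{op}>2\sqrt d+t]\le e^{-t^2/2}$.
- Product measures satisfy $\mathrm{TV}(\bigotimes_i P_i,\bigotimes_i P_i')^2\le\sum_i\int(\sqrt{dP_i}-\sqrt{dP_i'})^2$.

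## 4 General Communication Lower Bound for Distinguishing Problems

**Problem 4.1.** Let $\pi$ be a distribution on vectors $v\in\{-1,0,1\}^d$ with $k$ nonzero entries, such that $S(v)$ is $\gamma$-spread. Let $\mathcal D_0$ be a distribution on inputs, and let $\Phi$ map inputs to symmetric $d\times d$ matrices. Put $g_v(x)=\frac{\mu}{\sqrt N}v^\top\Phi(x)v$, and assume:

- **(A1)** $\mathbb E_{\mathcal D_0}e^{\langle A,\Phi\rangle}\le e^{\|A\|_F^2/2}$ for every matrix $A$. In particular, $\Phi$ is centered.
- **(A2)** $|g_v(x)|\le L^{-2}$ for every $x$ and every $v$ in the support of $\pi$.

Each of $N$ players holds one input. The players must distinguish between two cases.

1. $\mathbb P_0$: the inputs are i.i.d. from $\mathcal D_0$.
2. $\mathbb P_1$: we draw $v\sim\pi$, and the inputs are i.i.d. with density $1+g_v$ relative to $\mathcal D_0$.

Call $\pi$ *signed* if, given $S(v)$, the nonzero entries of $v$ are independent uniform signs.

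**Theorem 4.2.** *Let $d^2\le N\le d^{10}$ and $1\le M\le d^2$ be integers. Suppose that*
$$\mu^2\big(\gamma\sqrt M+k^2/d+1\big)\le L^{-10}, \tag{2}$$
*and that either $\pi$ is signed or $\mu^2k^4/d^2\le L^{-10}$. Then every blackboard protocol with at most $NM$ bits has advantage $o(1)$ in Problem 4.1.*

For the easy phase of sparse PCA, we also need a bound of the usual fixed-$v$ type. It is proved in Appendix A.

**Proposition 4.3.** *If $\pi$ is the prior of Problem 1.1, every protocol with at most $NM$ bits has advantage at most $\mu\sqrt{k^2/d+4\gamma M}$ in Problem 4.1.*

By fixing the randomness and padding, we may assume that the protocol is a deterministic binary tree of depth $NM$. We ignore nodes of probability zero. The inputs that reach a node $z$ form a rectangle $E_1\times\dots\times E_N$. Define
$$A_{i,z}=\frac{\mathbb E_{\mathcal D_0}[\Phi\mid E_i]}{\sqrt N},\qquad T_z(B)=\big(\langle A_{i,z},B\rangle\big)_{i\le N},\qquad y_{i,z}(v)=\mu\, v^\top A_{i,z}v .$$
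Then $y_{i,z}(v)=\mathbb E_{\mathcal D_0}[g_v\mid E_i]$, so $|y_{i,z}(v)|\le L^{-2}$. When $v$ is planted, $z$ is reached with probability $\mathbb P_0(z)R_z(v)$, where
$$R_z(v)=\prod_i(1+y_{i,z}(v)).$$

Call $z$ *regular* if it satisfies:

- **(R1)** $\|T_z(B)\|_2\le L\|B\|_F$ for all $B$.
- **(R2)** $\sum_i\|A_{i,z}\|_F^2\le3M$.
- **(R3)** $\sum_iy_{i,z}(v)^4\le L^{-4}$ for every $v$ in the support of $\pi$.

The root is regular, since $T_z=0$ there. The next lemma is proved in Appendix A.

**Lemma 4.4.** *Under $\mathbb P_0$, with probability $1-o(1)$ every node visited is regular.*

We prune the tree by stopping at the first irregular node. Every non-root node $z$ of the pruned tree then has a regular parent, denoted $z^-$.

For $2\le q\le L+1$, define
$$\Delta_z(v_1,\dots,v_q)=\sum_i\Big[\ln\Big(1+\sum_ay_{i,z}(v_a)\Big)-\sum_a\ln\big(1+y_{i,z}(v_a)\big)\Big].$$
For every antichain $\mathcal F$ of nodes,
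$$\sum_{z\in\mathcal F}\mathbb P_0(z)\,e^{\Delta_z(v_1,\dots,v_q)}\prod_aR_z(v_a)\le1. \tag{3}$$
Indeed, $1+\sum_ag_{v_a}$ is a probability density. The summand is the probability of reaching $z$ when all inputs are drawn independently from it.

For a distribution $\sigma$ on vectors in $\{-1,0,1\}^d$, put
$$B_\sigma=\mathbb E_{v\sim\sigma}vv^\top,\qquad J_\sigma=\mathbb E_{v,v'\sim\sigma}|S(v)\cap S(v')|,$$
where $v$ and $v'$ are independent.

**Lemma 4.5 (Superposition).** *Let $z$ be a non-root node of the pruned tree, and let $\sigma$ be a distribution on the support of $\pi$. For independent $v_1,\dots,v_q\sim\sigma$,*
$$\mathbb E\,\Delta_z\ge-20q^2\big(\mu^2\|T_{z^-}(B_\sigma)\|_2^2+3L^{-4}\big).$$

*Proof.* Fix a player $i$. Write $Y_a=y_{i,z}(v_a)$, $m=\mathbb EY_1$ and $\rho=|m|+\mathbb EY_1^2$. For $1\le a<q$, set $X=Y_1+\dots+Y_a$ and $Y=Y_{a+1}$. These are independent and bounded by $1/4$ in absolute value. With $\tilde X=X/(1+X)$ and $\tilde Y=Y/(1+Y)$,
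$$\ln\frac{1+X+Y}{(1+X)(1+Y)}=\ln(1-\tilde X\tilde Y)\ge-\tilde X\tilde Y-\tilde X^2\tilde Y^2 .$$
We have $|\tilde X-X|\le2X^2$ and $\tilde X^2\le2X^2$, and likewise for $Y$. Since $q|m|\le1$, we also have $\mathbb EX^2\le q\,\mathbb EY^2+q^2m^2\le q\rho$. Hence
$$|\mathbb E\tilde X|\le3q\rho,\qquad|\mathbb E\tilde Y|\le2\rho,\qquad\mathbb E\tilde X^2\,\mathbb E\tilde Y^2\le4q\rho^2 .$$
The expected logarithm is therefore at least $-10q\rho^2\ge-20q(m^2+\mathbb EY_1^4)$. Summing over $a$, player $i$ contributes at least $-20q^2(m^2+\mathbb EY_1^4)$ to $\mathbb E\Delta_z$.

For the player who speaks at $z^-$, we have $m^2+\mathbb EY_1^4\le2L^{-4}$. Every other player has $A_{i,z}=A_{i,z^-}$. Their terms $m^2$ sum to at most $\mu^2\|T_{z^-}(B_\sigma)\|_2^2$, and their fourth moments sum to at most $L^{-4}$ by (R3). ∎

Set
$$D=\big\lceil L^2(\gamma\sqrt M+k^2/d+1)\big\rceil .$$
Then $D\ge L^2$, and (2) gives $\mu^2D\le2L^{-8}$. The next lemma is proved in Section 4.2.

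**Lemma 4.6 (Good supports).** *Let $T(B)=(\langle A_i,B\rangle)_{i\le N}$ with each $A_i$ symmetric. Suppose $\|T(B)\|_2\le\|B\|_F$ for all $B$, and $\sum_i\|A_i\|_F^2\le M$. There is a family $\mathcal G$ of subsets of $[d]$ with two properties.*

*(a) If $S(v)\in\mathcal G$ for every $v$ in the support of $\sigma$, then $\|T(B_\sigma)\|_2^2=O(D(J_\sigma+D))$.*

*(b) If a finite measure $\nu$ on sets satisfies $\nu(U\subseteq S)\le Y(3\gamma)^{|U|}$ for all $U$, then $\nu(S\notin\mathcal G)\le2^{-D}Y$.*

### 4.1 Proof of Theorem 4.2

For a regular node $z$, let $\mathcal G_z$ be the family that Lemma 4.6 gives for $T_z/L$. At the root, take all subsets. For a non-root node $z$ of the pruned tree, define
$$\nu_z(v)=\pi(v)R_z(v)\mathbf 1[S(v)\in\mathcal G_{z^-}],\qquad Y_z=\max_{U\subseteq[d]}\frac{\nu_z(U\subseteq S(v))}{(3\gamma)^{|U|}} .$$
Thus $\nu_z$ is the unnormalized posterior, restricted to supports that were good one step earlier. Let $Z_z$ be its total mass.

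**Step 1: the restricted posterior is spread.** We show that every antichain $\mathcal F$ of non-root nodes satisfies
$$\sum_{z\in\mathcal F}\mathbb P_0(z)Y_z^r\le2^{D/2}\qquad(r=1,2). \tag{4}$$

Take $q=\lceil L\rceil$, and put
$$\Gamma=q^{-2}\sum_{a<b}|S(v_a)\cap S(v_b)|.$$
Fix $U$ and $z$ with $w=\nu_z(U\subseteq S(v))>0$. Let $\sigma$ be the distribution obtained by conditioning $\nu_z$ on $U\subseteq S(v)$. For independent draws from $\sigma$, we have $\mathbb E\Gamma\ge J_\sigma/4$. Lemmas 4.5 and 4.6(a) give
$$\mathbb E\Delta_z\ge-O(L^2)\big(\mu^2L^2D(J_\sigma+D)+L^{-4}\big)\ge-(J_\sigma+D)/4 .$$
Jensen's inequality now yields
$$w^qe^{-D}\le w^q\,\mathbb Ee^{\Delta_z+\Gamma}\le\mathbb E_{v_1,\dots,v_q\sim\pi}\Big[e^{\Delta_z+\Gamma}\prod_aR_z(v_a)\mathbf 1[U\subseteq S(v_a)]\Big].$$
Multiply by $\mathbb P_0(z)$, sum over $\mathcal F$, and apply (3):
$$\sum_{z\in\mathcal F}\mathbb P_0(z)\,\nu_z(U\subseteq S(v))^q\le e^D\,\mathbb E_{v_1,\dots,v_q\sim\pi}\Big[e^\Gamma\prod_a\mathbf 1[U\subseteq S(v_a)]\Big].$$

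The integrand is a multilinear polynomial with nonnegative coefficients in the indicators $\mathbf 1[j\in S(v_a)]$. As $\pi$ is $\gamma$-spread, replacing these by independent Bernoulli$(\gamma)$ variables can only increase its mean. That mean factors over coordinates. A coordinate in $U$ contributes at most $2\gamma^q$. Any other coordinate contributes at most $1+\gamma^2$, because $e^x\le1+2x$ on $[0,1/2]$. Since $\gamma^2d\le D$, the right side is at most $e^{2D}(2\gamma^q)^{|U|}$.

Bounding the maximum over $U$ by a sum gives
$$\sum_{z\in\mathcal F}\mathbb P_0(z)Y_z^q\le e^{2D}(1+2\cdot3^{-q})^d\le e^{2D+2}.$$
Hölder's inequality gives (4).

**Step 2: the restriction loses little mass.** Suppose the protocol ends at a leaf $z$ of the pruned tree, and the planted vector has $S(v)\notin\mathcal G_{z^-}$. Then the path contains a non-root internal node $u$ with $S(v)\in\mathcal G_{u^-}\setminus\mathcal G_u$. For a given $u$, this has probability $\mathbb P_0(u)\,\nu_u(S(v)\notin\mathcal G_u)$ under $\mathbb P_1$. By Lemma 4.6(b), that is at most $2^{-D}\mathbb P_0(u)Y_u$. Applying (4) at each depth, we obtain
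$$\sum_{\text{leaves }z}\mathbb P_0(z)Z_z\ge1-NM\,2^{-D/2}=1-o(1). \tag{5}$$

**Step 3: the second moment.** Let $\beta=80\mu^2L^2$, so that $\beta D=O(L^{-6})$. For a leaf $z$ and a pair $v,v'$, write
$$j=|S(v)\cap S(v')|,\qquad\xi=\Delta_z(v,v')+\beta\langle v,v'\rangle^2 .$$
If $Z_z>0$, apply Lemma 4.5 with $q=2$ and $\sigma=\nu_z/Z_z$. By (R1),
$$\|T_{z^-}(B_\sigma)\|_2^2\le L^2\|B_\sigma\|_F^2=L^2\,\mathbb E_{v,v'\sim\sigma}\langle v,v'\rangle^2 .$$
Hence $\mathbb E_{v,v'\sim\sigma}\,\xi\ge-240L^{-4}$. We have $1+\xi\le e^\xi$, and also $1+\xi\le1+N+k^2\le d^{11}$. Therefore
$$(1-240L^{-4})Z_z^2\le\iint(1+\xi)\,d\nu_z\,d\nu_z\le\iint_{j\le D}e^\xi\,d\nu_z\,d\nu_z+d^{11}\nu_z^{\otimes2}(j>D).$$
Since $D\ge L^2k^2/d$, large overlaps have small mass:
$$\nu_z^{\otimes2}(j>D)\le\binom dDY_z^2(3\gamma)^{2D}\le Y_z^2\Big(\frac{9ek^2}{dD}\Big)^D\le2^{-D}Y_z^2 .$$
Summing over leaves and using (3) and (4),
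$$(1-o(1))\sum_z\mathbb P_0(z)Z_z^2\le\mathbb E_{v,v'\sim\pi}\big[e^{\beta\langle v,v'\rangle^2}\mathbf 1[j\le D]\big]+o(1). \tag{6}$$

The expectation on the right is at most $1+o(1)$ under either hypothesis of the theorem.

- Suppose $\pi$ is signed. Given the supports, $\langle v,v'\rangle$ is a sum of $j$ independent signs. So the expectation is at most $(1-2\beta D)^{-1/2}$.
- Suppose $\mu^2k^4/d^2\le L^{-10}$. We use $|\langle v,v'\rangle|\le j$ and put $t_0=\lceil6k^2/d+L\rceil$. Since $\beta t_0^2=o(1)$, overlaps below $t_0$ contribute at most $1+o(1)$. For $t\ge t_0$, we have $\Pr[j\ge t]\le\binom dt\gamma^{2t}\le2^{-t}$. The other overlaps thus contribute at most $\sum_{t\ge t_0}2^{-t}e^{\beta Dt}=o(1)$.

**Step 4: conclusion.** Equations (5) and (6) give $\sum_z\mathbb P_0(z)(Z_z-1)^2=o(1)$. Since $\mathbb P_1(z)\ge\mathbb P_0(z)Z_z$, it follows that
$$\sum_{\text{leaves }z}\big(\mathbb P_0(z)-\mathbb P_1(z)\big)_+=o(1).$$
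Undoing the pruning increases this sum by at most the null probability of meeting an irregular node. That is $o(1)$ by Lemma 4.4. ∎

### 4.2 Constructing the good supports

We prove Lemma 4.6. The matrix $H=\sum_iA_i^2$ is positive semidefinite and has trace at most $M$. Let $Q$ project onto its eigenspaces with eigenvalue above $\sqrt M$, and let $P=I-Q$. Then
$$\operatorname{rank}Q\le\sqrt M,\qquad\|PHP\|_{op}\le\sqrt M. \tag{7}$$
Put $\tilde T(B)=T(PBP)$. Let $\mathcal C(S)$ be the set of vectors in $[-1,1]^d$ supported in $S$, and define
$$a(S)=\sup_{v\in\mathcal C(S)}\|Qv\|_2,\qquad b(S)=\sup_{v\in\mathcal C(S)}\big\|\tilde T\big(vv^\top-\operatorname{diag}(vv^\top)\big)\big\|_2 .$$
Both functions are increasing in $S$. Appendix A proves the following estimate.

**Claim 4.7.** *Let $V$ be $\kappa$-random, where $\kappa=\min\{1,6K\gamma L\}$. There is a constant $C_1$ such that every fixed $U$ with $|U|\le D$ satisfies*
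$$\mathbb E\,a(V\cup U)\le C_1\sqrt D,\qquad\mathbb E\,b(V\cup U)\le C_1D.$$

Let $\mathcal G$ consist of the sets with $a(S)\le10C_1\sqrt D$ and $b(S)\le10C_1D$. This family is closed under taking subsets.

*Proof of (a).* Put $p_j=\sigma(j\in S(v))$, so that $J_\sigma=\sum_jp_j^2$. Column $j$ of $QB_\sigma$ equals $\mathbb E[v_jQv]$ and has norm at most $10C_1\sqrt D\,p_j$. Hence $\|QB_\sigma\|_F=O(\sqrt{DJ_\sigma})$. We also have $\|\operatorname{diag}B_\sigma\|_F=\sqrt{J_\sigma}$. The decomposition $B_\sigma=QB_\sigma+PB_\sigma Q+PB_\sigma P$ gives
$$\|T(B_\sigma)\|_2\le2\|QB_\sigma\|_F+\|\operatorname{diag}B_\sigma\|_F+\mathbb E_\sigma\, b(S(v))=O\big(\sqrt{DJ_\sigma}+D\big).$$

*Proof of (b).* Scale so that $Y=1$. Let $\nu'$ be the restriction of $\nu$ to sets outside $\mathcal G$, and suppose its mass exceeds $2^{-D}$. Choose $U$ to maximize $f(U)=\nu'(U\subseteq S)/(6\gamma)^{|U|}$. Then
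$$2^{-D}<f(\emptyset)\le f(U)\le2^{-|U|},$$
so $|U|<D$. Draw $S$ from $\nu'$ conditioned on $U\subseteq S$. By maximality, $S\setminus U$ is $6\gamma$-spread. Fact 3.1 shows that $V\cup U\notin\mathcal G$ with probability at least $0.9$. Claim 4.7 and Markov's inequality bound this probability by $0.2$, a contradiction. ∎

## 5 Memory-Sample Tradeoffs for Sparse PCA

Recall that $\lambda=n\alpha^2$ and that $\lambda^*$ is defined in (1).

**Theorem 5.1.** *Let $d^3\le n\le d^{10}$ and $1\le M\le d^2$. The following hold for Problem 1.1, with an absolute constant $C$.*

1. *If $\lambda\le L^{-11}\lambda^*(M)$, every $p$-pass, $s$-bit algorithm with $ps\le M$ has advantage $o(1)$.*
2. *If $\lambda\ge CL\,\lambda^*(M)$, a one-pass algorithm with $O(ML)$ bits has advantage at least $0.9$.*

*Proof.* Part 2 uses three standard tests, which we analyze in Appendix B.

For Part 1, take $N=\lceil n/d\rceil$ players and give each one $d$ samples, the rows of a matrix $X$. The algorithm ignores any surplus samples. Let $\tilde X$ be the matrix nearest to $X$ in Frobenius norm among those with operator norm at most $3\sqrt d$. Set
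$$\Phi(X)=\frac{\tilde X^\top\tilde X-\mathbb E_0\tilde X^\top\tilde X}{6\sqrt d},\qquad\mu=\frac{3\alpha\sqrt{dN}}k .$$
Then $\mu^2\le18\lambda/k^2$ and $g_v=\frac\alpha{2k}\big(\|\tilde Xv\|^2-\mathbb E_0\|\tilde Xv\|^2\big)$.

Projection onto a convex set is $1$-Lipschitz, so $\Phi$ is $1$-Lipschitz in Frobenius norm. This gives (A1). For (A2), we have $|g_v|\le4.5\alpha d$ and $\alpha^2d^2\le\lambda/d\le L^{-11}$. The prior is signed and $\gamma$-spread. We therefore have an instance of Problem 4.1.

We next compare its planted law with the true one. Let $\Lambda_v$ be the true likelihood ratio of a block, and let $g_v^\circ=\frac\alpha2(\|Xv\|^2/k-d)$. Direct calculation gives
$$\mathbb E_0\Lambda_v^2=(1-\alpha^2)^{-d/2},\qquad\mathbb E_0[\Lambda_vg_v^\circ]=\mathbb E_0(g_v^\circ)^2=d\alpha^2/2 .$$
So $\mathbb E_0(\Lambda_v-1-g_v^\circ)^2=O(d^2\alpha^4)$. The tail bound for $\|X\|_{op}$ gives $\mathbb E_0(g_v-g_v^\circ)^2=e^{-\Omega(d)}$. As $1+g_v\ge1/2$, the squared total variation distance between the two planted laws is at most
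$$2N\,\mathbb E_0(\Lambda_v-1-g_v)^2=O(\lambda^2d/n)+o(1)=o(1).$$

It remains to bound the advantage in Problem 4.1 of a protocol with $NM$ bits. If $k^2\ge dk/M$, then $\lambda\le2k^2L^{-11}$, and
$$\mu^2\big(\gamma\sqrt M+k^2/d+1\big)\le18\Big(\frac{\lambda\sqrt M}{dk}+\frac\lambda d+\frac\lambda{k^2}\Big)\le72L^{-11}.$$
Theorem 4.2 applies. Otherwise $\lambda\le2L^{-11}dk/M$, and
$$\mu^2(k^2/d+4\gamma M)\le18\Big(\frac\lambda d+\frac{4\lambda M}{dk}\Big)=o(1).$$
Proposition 4.3 applies. ∎

**Remark 5.2.** The spike in [GHPS26] is nonnegative. For that prior, the same proof uses the second alternative of Theorem 4.2. It rules out detection whenever $\lambda\le L^{-11}\min\{d,\ k^2,\ d^2/k^2,\ dk/\sqrt M\}$.

## 6 Multi-pass Streaming Bounds for Planted Submatrices

**Problem 6.1.** The stream consists of $d\times d$ matrices $X^1,\dots,X^N$. Under the null, all entries are independent standard normals. In the planted case, $v$ is the indicator vector of a uniform $k$-subset of $[d]$, and $\frac\mu{\sqrt N}vv^\top$ is added to every matrix.

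The stream is a sequence of additive updates to $\bar X=N^{-1/2}\sum_iX^i$. This matrix is a standard instance of submatrix detection with mean $\mu$.

**Theorem 6.2.** *Let $d^2\le N\le d^{10}$, $1\le M\le d^2$ and $0<\mu\le1$. The following hold for Problem 6.1, with an absolute constant $C$.*

1. *Suppose $\mu^2\le L^{-11}\min\{1,\ d^2/k^4,\ d/(k\sqrt M)\}$. Every protocol with one matrix per player and at most $NM$ bits has advantage $o(1)$. So does every $p$-pass, $s$-bit algorithm with $ps\le M$.*
2. *Suppose $\mu^2\ge CL\min\{d^2/k^4,\ d/(k\sqrt M)\}$. A one-pass algorithm with $O(ML)$ bits has advantage at least $0.9$.*

*Proof.* Part 2 is proved in Appendix B. For Part 1, note that $\mu^2k^2/d$ is the geometric mean of $\mu^2$ and $\mu^2k^4/d^2$. It is therefore at most $L^{-11}$, and (2) holds.

Define $\tilde X$ as in Section 5, and take $\Phi=(\tilde X+\tilde X^\top)/2$. This map is odd and $1$-Lipschitz, so (A1) holds. With $\eta=\mu/\sqrt N$, we have $|g_v|\le3\eta k\sqrt d\le3\mu k/\sqrt d$, which gives (A2). The true likelihood ratio $\Lambda_v$ of one matrix satisfies
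$$\mathbb E_0(\Lambda_v-1-\eta\,v^\top Xv)^2=e^{\eta^2k^2}-1-\eta^2k^2=O(\eta^4k^4).$$
As in Section 5, passing to Problem 4.1 costs $O(N\eta^4k^4)+o(1)$ in squared total variation. This is $o(1)$, since $N\eta^4k^4\le(\mu^2k^2/d)^2$. Now apply Theorem 4.2. ∎

Taking signs of the entries above the diagonal turns the matrices into graphs. So the lower bound also holds for a stream of $G(d,1/2)$ graphs that share a planted $k$-vertex subgraph of density $1/2+\Theta(\mu/\sqrt N)$. It also has a consequence for a single matrix.

**Corollary 6.3.** *Let $1\le m\le d^2/L^2$ and $\mu^2\le L^{-12}\min\{1,\ d^2/k^4,\ d/(k\sqrt m)\}$. Every algorithm that makes $m$ adaptive linear measurements of $\bar X$ has advantage $o(1)$.*

*Proof.* By Gram–Schmidt, assume that the queries $B_1,\dots,B_m$ are orthonormal. Take Problem 6.1 with $N=d^2$ and signal $\sqrt2\mu$, and let $\bar X'$ be its normalized sum. For an independent standard Gaussian matrix $G$, the matrix $(\bar X'+G)/\sqrt2$ is distributed as $\bar X$. Given the players' inputs and the earlier answers, the answer to query $B_t$ has law $N(\langle B_t,\bar X'\rangle/\sqrt2,\ 1/2)$.

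To simulate it, each player writes $\langle B_t,X^i\rangle$ to accuracy $d^{-10}$. This takes $O(L)$ bits unless some $\|X^i\|_F$ exceeds $d^2$, an event of probability $o(1)$. The players then sample the answer with public randomness. Rounding costs $O(md^{-9})$ in total variation. Apply Theorem 6.2 with $M=O(mL)$. ∎

## Appendix A. Proofs from Section 4

**Proof of Lemma 4.4.** Write $x^i$ for the input of player $i$. If $\|B\|_F=1$, then (A1) implies $\mathbb E_0e^{\langle B,\Phi\rangle^2/4}\le\sqrt2$.

*(R1).* Let $W=\sup_{\|B\|_F=1}\frac1N\sum_i\langle B,\Phi(x^i)\rangle^2$. A $1/2$-net of the unit sphere, of size at most $5^{d^2}$, gives
$$\mathbb E_0W\le\frac{16}N\ln\big(5^{d^2}2^{N/2}\big)=O(1).$$
By Jensen's inequality, $\|T_z(B)\|_2^2\le\mathbb E_0[W\mid z]\,\|B\|_F^2$. Along the protocol, $\mathbb E_0[W\mid z]$ is a nonnegative martingale. By Doob's inequality, it ever exceeds $L^2$ with probability $O(L^{-2})$.

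*(R2).* For an event $E$, let $A=\mathbb E_{\mathcal D_0}[\Phi\mid E]$. Jensen's inequality and (A1) give $\mathcal D_0(E)e^{\|A\|_F^2}\le e^{\|A\|_F^2/2}$. Hence
$$\sum_i\|A_{i,z}\|_F^2\le\frac2N\ln\frac1{\mathbb P_0(z)}. \tag{8}$$
Leaves with $\mathbb P_0(z)<4^{-NM}$ have total probability at most $2^{-NM}$. On the path to any other leaf, the right side of (8) is at most $2M\ln4<3M$.

*(R3).* Fix $v$. Put $G_i=\langle vv^\top/k,\Phi(x^i)\rangle$, $t=4\ln N$ and $\Xi_v=\sum_i(G_i^2-t)_+$. Then
$$\mathbb E_0e^{\Xi_v/4}\le(1+\sqrt2/N)^N=O(1).$$
A union bound over at most $3^d$ vectors gives $\mathbb E_0\max_v\Xi_v^2=O(d^2)$. Moreover, $\sum_iG_i^4\le2Nt^2+2\Xi_v^2$. So $W'=\max_v\sum_ig_v(x^i)^4$ satisfies
$$\mathbb E_0W'\le\frac{\mu^4k^4}{N^2}\,O(NL^2)=O(L^{-18}),$$
by (2) and $N\ge d^2$. Finally, $\sum_iy_{i,z}(v)^4\le\mathbb E_0[W'\mid z]$, and Doob's inequality applies again. ∎

**Proof of Proposition 4.3.** Let $z$ be the final transcript, drawn under $\mathbb P_0$. We have $\mathbb E_0y_{i,z}(v)=0$, and $-\ln(1+y)\le-y+y^2$ for $|y|\le1/2$. So the KL divergence $\mathbb E_0[-\ln R_z(v)]$ is at most $\mathbb E_0\sum_iy_{i,z}(v)^2$.

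Let $\gamma_2=\frac{k(k-1)}{d(d-1)}\le\gamma^2$. For symmetric $A$,
$$\mathbb E_v(v^\top Av)^2=\gamma_2(\operatorname{tr}A)^2+(\gamma-\gamma_2)\sum_jA_{jj}^2+2\gamma_2\sum_{j\ne j'}A_{jj'}^2\le\gamma^2(\operatorname{tr}A)^2+2\gamma\|A\|_F^2 .$$
Jensen's inequality and (A1) give $\mathbb E_0\sum_i(\operatorname{tr}A_{i,z})^2\le d$. The transcript has entropy at most $NM$, so (8) gives $\mathbb E_0\sum_i\|A_{i,z}\|_F^2\le2M$. The average KL divergence is thus at most $\mu^2(k^2/d+4\gamma M)$. Convexity and Pinsker's inequality finish the proof. ∎

**Proof of Claim 4.7.** Let $r=\kappa\sqrt d+\sqrt D$. By the definition of $D$, we have $r=O(\sqrt D)$ and $\kappa L\sqrt M=O(D)$. Let $\zeta$ have independent uniform signs on a $\kappa$-random set, and zeros elsewhere.

We first show that every seminorm with $\|x\|_*\le\ell\|x\|_2$ satisfies
$$\mathbb E\sup_{v\in\mathcal C(V\cup U)}\|v\|_*\le\ell r+2\,\mathbb E\|\zeta\|_* . \tag{9}$$
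The coordinates in $U$ contribute at most $\ell\sqrt D$. Write $\|x\|_*=\sup_w\langle w,x\rangle$, where $w$ ranges over a symmetric set of vectors of length at most $\ell$. The coordinates in $V$ contribute at most
$$\mathbb E\sup_w\sum_{j\in V}|w_j|\le\kappa\sqrt d\,\ell+2\,\mathbb E\sup_w\sum_j\zeta_j|w_j|\le\kappa\sqrt d\,\ell+2\,\mathbb E\sup_w\sum_j\zeta_jw_j .$$
The two steps are symmetrization and the Rademacher contraction principle [LT91]. This proves (9).

Apply (9) to $\|Qx\|_2$. By (7), we get $\mathbb E\,a(V\cup U)\le r+2(\kappa\sqrt M)^{1/2}=O(\sqrt D)$.

For $b$, consider the symmetric bilinear map $F(u,v)=\tilde T(uv^\top)$. It satisfies $\|F(u,v)\|_2\le\|u\|_2\|v\|_2$. The $N\times d$ matrices $F_j=F(e_j,\cdot)$ have operator norm at most $1$. For unit vectors $x$ and $y$,
$$\sum_j\|F_jx\|_2^2=\sum_i\|PA_iPx\|_2^2\le\sqrt M,\qquad\sum_j\|F_j^\top y\|_2^2=\Big\|\sum_iy_iPA_iP\Big\|_F^2\le1 .$$
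The first bound uses (7), and the second uses the operator norm of $T$. Fact 3.2 gives
$$\omega:=\mathbb E\|F(\zeta,\cdot)\|_{op}=O\Big(\sqrt{\kappa L\sqrt M}+L\Big)=O(\sqrt D).$$

Let $V'$ and $\zeta'$ be independent copies of $V$ and $\zeta$. Below, $u$ ranges over $\mathcal C(V\cup U)$ and $v$ over $\mathcal C(V'\cup U)$. Applying (9) first in $v$ and then in $u$,
$$\begin{aligned}\mathbb E\sup_{u,v}\|F(u,v)\|_2&\le r\,\mathbb E\sup_u\|F(u,\cdot)\|_{op}+2\,\mathbb E\sup_u\|F(u,\zeta')\|_2\\&\le r(r+2\omega)+2\big(r\omega+2\,\mathbb E\|F(\zeta,\zeta')\|_2\big)=O(D).\end{aligned}\tag{10}$$
The last step uses $\mathbb E\|F(\zeta,\zeta')\|_2^2\le\kappa^2M$.

Finally, let $I$ be a uniform subset of $[d]$, and let $v_I$ be $v$ with the coordinates outside $I$ set to zero. Then
$$vv^\top-\operatorname{diag}(vv^\top)=4\,\mathbb E_I\,v_Iv_{I^c}^\top .$$
For fixed $I$, the pair $(V\cap I,V\setminus I)$ has the same law as $(V\cap I,V'\setminus I)$. Hence $\mathbb E\,b(V\cup U)$ is at most four times the left side of (10). ∎

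## Appendix B. Proofs from Sections 5 and 6

Each test below keeps at most $M$ running sums. We round every summand to a multiple of $d^{-30}$. The rounding error is negligible, and with probability $1-o(1)$ each sum fits in $O(L)$ bits.

Put $h=\lfloor\sqrt M\rfloor$ and $j=\lceil kh/(2d)\rceil$. If $kh/d\ge100$, the Chernoff bound for sampling without replacement shows that $|S(v)\cap[h]|\ge j$ with probability at least $0.99$.

**Proof of Theorem 5.1, Part 2.** There is one test for each term of (1). Write $x^1,\dots,x^n$ for the samples.

*Case $\lambda\ge Cd$.* Keep $\sum_t\|x^t\|^2$. Planting raises its mean by $n\alpha$, and its variance is $O(nd)$ in both cases. Chebyshev's inequality suffices.

*Case $\lambda\ge CL(k^2+dk/M)$.* The first $\min\{d,\lceil5d/k\rceil\}$ coordinates meet $S(v)$ with probability at least $0.99$. Split them into at most $M$ groups, each of size at most $g=1+6d/(kM)$. Keep the sum of squares over each group. Under the null, all these sums lie within $O(\sqrt{ngL})$ of their means with probability $1-o(1)$. A group that meets $S(v)$ has its mean raised by at least $n\alpha/k$, and has variance $O(ng)$. Thresholding succeeds once $\lambda$ exceeds a large constant times $Lk^2g$.

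*Case $\lambda\ge CL\,dk/\sqrt M$.* If $kh/d<100$, then $k^2+dk/M=O(dk/\sqrt M)$, and the previous test applies after enlarging $C$. Otherwise, keep the sample covariance $\hat\Sigma$ on $[h]$. Maximize $u^\top\hat\Sigma u/j$ over the vectors $u\in\{-1,0,1\}^h$ with $j$ nonzero entries.

Under the null, chi-squared tail bounds and a union bound over at most $(2d)^j$ vectors give a maximum of $1+O(\sqrt{jL/n})$. In the planted case, a restriction of $v$ gives at least $1+\alpha j/k-O(n^{-1/2})$ with probability $0.98$. Thresholding succeeds because $k^2/j\le4dk/\sqrt M$. ∎

**Proof of Theorem 6.2, Part 2.** The sum of all entries of $\bar X$ has standard deviation $d$, and planting raises its mean by $\mu k^2$. This handles $\mu^2\ge Cd^2/k^4$.

Otherwise $1\ge\mu^2\ge CLd/(k\sqrt M)$, so $kh/d\ge100$. Keep $\bar X$ on $[h]\times[h]$, and maximize the sum over its $j\times j$ principal submatrices. Under the null, the maximum is $O(j^{3/2}\sqrt L)$ with probability $1-o(1)$. In the planted case, it is at least $\mu j^2-O(j)$ with probability $0.98$. Since $\mu^2j\ge CL/4$, thresholding succeeds. ∎
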